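\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\title{Topological expanders on spheres and linear waists of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vol}{\textup{vol}}
\newcommand{\HC}{\textup{HC}}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Var}{\textup{Var}}
\newcommand{\SL}{\textup{SL}}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed smooth manifold of dimension $n\geq 4$ carries Riemannian metrics of bounded geometry and arbitrarily large volume with the following property. For each $q\leq n-3$, every continuous map to $\R^q$ has a fibre whose $(n-q)$-dimensional Hausdorff measure is at least a fixed proportion of the volume. This is the largest possible order of growth.

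As a consequence, the manifold has bounded degree triangulations whose $q$-skeleta are topological expanders. In particular, for every $q$, topological expanders in the sense of Gromov can be chosen to be skeleta of bounded degree triangulations of the sphere $S^{q+3}$. The two remaining codimensions, $q=n-2$ and $q=n-1$, are not settled here.
\end{abstract}

\section{Introduction}

The \textbf{$q$-waist} of a closed Riemannian $n$-manifold $(M,g)$ is the infimum, over continuous maps $f:M\to\R^q$, of $\sup_y\mathcal H^{n-q}(f^{-1}(y))$, where $\mathcal H$ denotes Hausdorff measure. For round spheres it has order $\vol^{(n-q)/n}$ \cite{Gro83}, and Guth proved an upper bound of this order for the width of Euclidean domains \cite{Guth}. Say that $g$ has \textbf{bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. For such metrics the waist is at most a constant multiple of the volume.

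The combinatorial counterpart of a linear waist is topological expansion. A sequence of finite $q$-dimensional complexes of growing size is a \textbf{topological expander} if there is some $c>0$ such that every continuous map from one of them to $\R^q$ has a fibre meeting at least a $c$-proportion of the $q$-simplices. Gromov asked for examples of bounded degree \cite{Gro10}. These were found by Kaufman-Kazhdan-Lubotzky for $q=2$ and by Evra-Kaufman in general \cite{KKL,EK}. They come from quotients of affine buildings, and their topology grows with their size. The same growth of topology occurs in the waist inequalities of Bader-Sauer for covers of manifolds with Kazhdan fundamental group \cite{BS}.

This paper asks whether that growth is needed: can a \emph{fixed} manifold, such as a sphere, be made into a topological expander? For $q=1$ this is a well-known problem. Fixed surfaces cannot be, by separator theorems such as \cite{LT}. Kalai conjectured that graphs of simple polytopes also have small separators. Loiskekoski-Ziegler disproved this with examples that are within a polylogarithmic factor of linear \cite{LZ}, and Lackenby-Souto have announced triangulations of $S^3$ whose dual graphs are expanders. Related Riemannian examples are given in \cite{PS}. For $q\geq 2$ we know of no published example, on any fixed manifold of any dimension.

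\subsection{Linear waists}

We measure fibres by Hausdorff content at scales at most $1$:
\[
 \HC^s(A)=\inf\Big\{\sum_i r_i^s\ :\ A\subseteq\bigcup_i B(x_i;r_i),\ 0<r_i\leq 1\Big\},
\]
where the balls are open. Up to a constant, this is a lower bound both for $\mathcal H^s(A)$ and for the number of unit balls needed to cover $A$.

\begin{theorem}\label{thm:main}
Let $M$ be a closed smooth manifold of dimension $n\geq 4$. There exist $c>0$ and bounded geometry metrics $(g_k)$ on $M$, with $\vol(M,g_k)\to\infty$, such that the following holds. For every $k$, every $1\leq q\leq n-3$ and every continuous $f:M\to\R^q$, there is some $y\in\R^q$ with
\[
 \HC^{n-q}_{g_k}\big(f^{-1}(y)\big)\geq c\,\vol(M,g_k).
\]
In particular, the $q$-waist of $(M,g_k)$ is comparable to its volume.
\end{theorem}

\subsection{Triangulations}

\begin{corollary}\label{cor:tri}
Every closed smooth manifold of dimension $n\geq 4$ has triangulations $(K_k)$ of uniformly bounded degree such that, for every $1\leq q\leq n-3$, the $q$-skeleta of the $K_k$ form a topological expander.
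\end{corollary}

We use the following standard fact \cite{BDG,Bow}: a closed $n$-manifold of bounded geometry has a triangulation of degree at most $C(n)$ whose unit simplicial metric is $C(n)$-biLipschitz to the given one. Mapping such a triangulation to $\R^q$ by a generic simplexwise affine map proves the linear upper bound on waists mentioned above.

\subsection{Solenoids and rational cycles}

Large overlap passes from an expander to any host which receives it with bounded multiplicity and comparable volume. This is the method of coarse constructions used by Hume \cite{Hume}, and we apply it to rational chain maps in place of continuous maps. Chain maps need far less room than embeddings do, which is what allows $n=q+3$.

Our expanders form a tower of cyclic covers of a quotient of a building. Their expansion is known, and we include a proof because we need rational coefficients. The new step is Theorem \ref{thm:N}. It produces a single codimension two submanifold $N\subset\R^n$ whose covers receive chain maps from the whole tower, and on which every cyclic cover in the tower is induced by a map to the circle, with uniformly bounded derivatives. Each cover of $N$ then embeds in a tubular neighbourhood of the previous one, just as the circles do in the Smale-Williams solenoid. We give each tube unit thickness. The volumes of the tubes form a geometric series, so the innermost one occupies a definite proportion of the manifold.

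\subsection{Questions}

Theorem \ref{thm:main} covers fibres of dimension at least three. Our method needs one dimension to carry a cycle with twisted coefficients and two more for the solenoid, so it gives nothing in the remaining cases.

\begin{question}
Does $S^n$ have bounded geometry metrics of unbounded volume with linear $q$-waist when $q=n-2\geq 2$, or when $q=n-1\geq 2$?
\end{question}

\begin{question}
For $M=S^n$, can the triangulations in Corollary \ref{cor:tri} be chosen to be boundaries of convex polytopes?
\end{question}

\subsection{Plan of the paper}

In \S\ref{sec:tower} we set up the tower of expanders and prove an overlap statement for chain maps. The submanifold $N$ is constructed in \S\ref{sec:N}, and the metrics in \S\ref{sec:metric}. Theorem \ref{thm:main} and Corollary \ref{cor:tri} are proved in \S\ref{sec:lower}.

Throughout, $d=n-2\geq 2$. Chains and cochains have rational coefficients unless stated otherwise. The letters $c$ and $C$ denote positive constants which may change from line to line but never depend on $k$.

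\section{A tower of expanders}\label{sec:tower}

This section proves Proposition \ref{prop:overlap}, which is the only form in which expansion is used later.

\subsection{The tower}

Let $\ell$ be a prime, which will be chosen large in terms of $d$, and let $\cB$ be the Bruhat-Tits building of $\SL_{d+1}(\Q_\ell)$. We recall the following facts \cite{AB,BoSe}.
\begin{itemize}
\item $\cB$ is a contractible, locally finite complex of dimension $d$. Its vertices have $d+1$ types, and $\SL_{d+1}(\Q_\ell)$ acts chamber-transitively, preserving types.
\item The link of each non-empty simplex is a finite spherical building whose apartments have at most $(d+1)!$ chambers.
\item Each one-dimensional link is a complete bipartite graph or the incidence graph of a projective plane of order $\ell$.
\item $H^j_c(\cB;\Q)=0$ for all $j<d$.
\end{itemize}

The group $\SL_{d+1}(\Q_\ell)$ contains a cocompact lattice \cite{BH}. A finitely generated linear group in characteristic zero is residually finite, and is virtually residually-$p$ for some prime $p$ \cite{Weh}. Passing to a subgroup of finite index, we obtain a cocompact lattice $\Gamma$ which is residually-$p$ and whose non-trivial elements move every vertex a distance at least $4$.

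Every finite index subgroup of $\Gamma$ surjects onto $\Z/p$. We may therefore choose subgroups and surjective homomorphisms
\[
 \Gamma=\Gamma_0>\Gamma_1>\Gamma_2>\cdots,\qquad \chi_k:\Gamma_{k-1}\to\Z/p,\qquad \Gamma_k=\ker\chi_k .
\]
Set $X_k=\Gamma_k\backslash\cB$. This is a connected simplicial complex with the same links as $\cB$, and its number of simplices is comparable to $p^k$.

Let $Y$ be $X_k$ or one of its links. We write $|z|$ for the number of simplices in the support of a cochain $z$ on $Y$. If $z$ has degree $j$, we also set
\[
 \|z\|=\mathbb P\big(z(x_0,\ldots,x_j)\neq 0\big),
\]
where $(x_0,x_1,\ldots)$ lists the vertices of a uniformly random chamber of $Y$ in a uniformly random order. On $X_k$, the quantity $\|z\|$ is comparable to $p^{-k}|z|$.

\subsection{Links}

The first lemma is the cone argument of Gromov and Lubotzky-Meshulam-Mozes \cite{Gro10,LMM}. Here we use augmented chains and cochains.

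\begin{lemma}\label{lem:link}
There is some $\beta=\beta(d)>0$ with the following property. If $Y$ is the link of a non-empty simplex in $X_k$ and $z\in C^j(Y)$ with $-1\leq j<\dim Y$, then
\[
 \|\delta z\|\geq\beta\min_{y\in C^{j-1}(Y)}\|z-\delta y\|.
\]
\end{lemma}

\begin{proof}
Fix a chamber of $Y$. For each simplex $\sigma$, let $A_\sigma$ be the intersection of all apartments containing this chamber and $\sigma$. It is a convex chamber subcomplex of an apartment, so it is either the whole apartment or contractible. Moreover, $A_{\sigma'}\subseteq A_\sigma$ whenever $\sigma'\subseteq\sigma$.

By induction on $\dim\sigma<\dim Y$, we can therefore choose chains $b(\sigma)$ in $A_\sigma$ with $\partial b+b\partial=\mathrm{id}$. Each $b(\sigma)$ involves at most $2^d(d+1)!$ simplices.

For a type-preserving automorphism $\alpha$ of $Y$, put $b^\alpha=\alpha b\alpha^{-1}$. Then
\[
 z-\delta(z\circ b^\alpha)=(\delta z)\circ b^\alpha .
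\]
Choose $\alpha$ uniformly at random. The image under $\alpha$ of a fixed $(j+1)$-simplex is uniform among the simplices of its type, so it lies in the support of $\delta z$ with probability at most $2^d\|\delta z\|$. Hence the expected norm of the right hand side is at most $4^d(d+1)!\,\|\delta z\|$.
\end{proof}

Next we use Oppenheim's descent theorem \cite{Opp}. Suppose that a finite pure $d$-complex and all its links of positive dimension are connected, and that the random walks on its one-dimensional links have second eigenvalue at most $\lambda_0\leq 1/d$. Then the chamber-weighted random walks on the $1$-skeleta of the complex and of all these links have second eigenvalue at most $\lambda=\lambda_0/(1-(d-1)\lambda_0)$. For $X_k$ we may take $\lambda_0=\ell^{-1/2}$. Thus $\lambda$ is independent of $k$, and $\lambda\to 0$ as $\ell\to\infty$.

\begin{lemma}\label{lem:mix}
Let $Y$ be $X_k$ or a link in it, and let $(v,w_1,\ldots,w_t)$ be the first $t+1$ vertices of a random ordered chamber of $Y$. For non-negative functions $a=a(v)$ and $b=b(w_1,\ldots,w_t)$, we have
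\[
 \E[ab]\leq (d+1)!\,\E[a]\,\E[b]+d^2\lambda\sqrt{\E[a^2]\,\E[b^2]}.
\]
\end{lemma}

\begin{proof}
Consider $X_k$ or any link with $s\geq 2$ types, and let $f,f'$ be functions of mean zero and variance one on two different types. Applying the eigenvalue bound to $f+f'$, extended by zero, gives $\E[ff']\leq(s-1)\lambda\leq d\lambda$.

Now condition on the types of $v,w_1,\ldots,w_t$, and reveal $w_1,\ldots,w_t$ one at a time. Using the previous bound in the link of the vertices already revealed, we see that each step increases the variance of the conditional expectation of $a$ by at most $(d\lambda)^2\Var(a)$. Therefore
\[
 \Var\big(\E[a\mid w_1,\ldots,w_t]\big)\leq d^3\lambda^2\Var(a).
\]
This proves the inequality for fixed types, without the factor $(d+1)!$. Each sequence of types has probability at least $1/(d+1)!$, so the result follows by averaging and the Cauchy-Schwarz inequality.
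\end{proof}

\subsection{Small cocycles}

Over $\Z/2$ the next result is due to Evra-Kaufman \cite{EK}. Versions for general coefficients are due to Kaufman-Mass and Dikstein-Dinur \cite{KM,DD}, and our proof follows the local-to-global argument of \cite{DD}.

\begin{proposition}\label{prop:fill}
For $\ell$ sufficiently large there exist $\mu,C>0$ such that the following holds for all $k$ and all $0\leq j\leq d-1$. If $z$ is a $j$-cocycle on $X_k$ with $|z|\leq\mu p^k$, then $z=\delta y$ for some $y$ with $|y|\leq C|z|$. For $j=0$ this means that $z=0$.
\end{proposition}

\begin{proof}
The case $j=0$ holds because $X_k$ is connected, so assume $j\geq 1$.

Call $z$ \emph{locally minimal} if $\|z\|$ cannot be decreased by adding some $\delta y$, where all simplices in the support of $y$ share a vertex. Such a $y$ has bounded support, and each decrease in $\|z\|$ is at least $cp^{-k}$. So we reach a locally minimal cocycle after at most $C|z|$ steps. It now suffices to bound $\|z\|$ from below, independently of $k$, for every non-zero locally minimal cocycle $z$.

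For $0\leq i\leq j+1$ and $\tau=(x_0,\ldots,x_{i-1})$, define a cochain on the link of $\tau$ by $z_\tau(\eta)=z(\tau\eta)$. Set
\[
 a_i(\tau)=\|z_\tau\|\qquad\textup{and}\qquad m_i=\E\big[a_i(x_0,\ldots,x_{i-1})^2\big].
\]
Note that $m_0=\|z\|^2$ and $m_{j+1}=\|z\|$.

Let $i\geq 1$. Adding a coboundary to $z_\tau$ is achieved by adding $\delta y$ to $z$, with $y$ supported on simplices containing $\tau$, and this changes $z$ only on simplices containing $\tau$. By local minimality and Lemma \ref{lem:link}, we get $\|\delta z_\tau\|\geq\beta a_i(\tau)$.

Let $b$ be the indicator function of the support of $z$. Since $\delta z=0$, if $\delta z_\tau(x_i,\ldots,x_{j+1})\neq 0$ then $b(x_0,\ldots,\widehat{x_l},\ldots,x_{j+1})=1$ for some $l<i$. Multiplying by $a_i(\tau)$, taking expectations and using the symmetry between the vertices of $\tau$, we find
\[
 \beta m_i\leq i\,\E\big[a_i(x_0,\ldots,x_{i-1})\,b(x_0,\ldots,\widehat{x_{i-1}},\ldots,x_{j+1})\big].
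\]
Condition on $\eta=(x_0,\ldots,x_{i-2})$. Both factors take values in $[0,1]$ and have conditional mean $a_{i-1}(\eta)$. Applying Lemma \ref{lem:mix} in the link of $\eta$ (which is $X_k$ when $i=1$) gives
\[
 \beta m_i\leq i\big((d+1)!\,m_{i-1}+d^2\lambda\|z\|\big).
\]
Iterating, $\|z\|\leq K(\|z\|^2+\lambda\|z\|)$, where $K$ depends only on $d$. Choose $\ell$ so that $K\lambda\leq\frac12$. Then $z=0$ or $\|z\|\geq 1/(2K)$.
\end{proof}

We fix such an $\ell$ for the rest of the paper.

\subsection{Overlap for chain maps}

The following is Gromov's filling argument \cite{Gro10} (cf.\ \cite{DKW}). We allow the map to depend on the point of the target. For a singular chain $\gamma$, we write $\langle\gamma\rangle$ for the union of the images of its simplices.

\begin{proposition}\label{prop:overlap}
There is some $\varepsilon>0$ with the following property. Let $1\leq q\leq d-1$, let $S$ be a topological space, and let $\phi$ be an augmentation-preserving chain map from $C_{\leq q}(X_k)$ to the singular chains of $S$. Let $Q\subset\R^q$ be a triangulated cube centred at $0$, and let $f$ be a continuous map from $S\times Q$ to the interior of $Q$.

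Then there is a simplex $\tau$ of $Q$ such that at least $\varepsilon p^k$ simplices $\sigma$ of $X_k$ of dimension $q-\dim\tau$ satisfy
\[
 f(x,y)=y\quad\textup{for some }(x,y)\in\langle\phi(\sigma)\rangle\times\tau .
\]
\end{proposition}

\begin{proof}
Put $\Phi(x,y)=y-f(x,y)$. Let $\theta$ be a singular cocycle representing the orientation class in $H^q(\R^q,\R^q\setminus\{0\})$. For each $j$-simplex $\tau$ of $Q$, define $F(\tau)\in C^{q-j}(X_k)$ by
\[
 F(\tau)(\sigma)=\pm\,\theta\big(\Phi_*(\phi(\sigma)\times\tau)\big).
\]
As $\theta$ is a cocycle, we can choose the signs, depending only on $j$, so that $\delta F(\tau)=F(\partial\tau)$ for $j\geq 1$.

We have $F(\tau)(\sigma)=0$ unless $\Phi$ has a zero on $\langle\phi(\sigma)\rangle\times\tau$. In particular, $F$ vanishes on $\partial Q$. Joining a vertex $w$ to $\partial Q$ by a path shows that $F(w)$ is a coboundary, and hence a cocycle on $X_k$. Each map $\Phi(x,\cdot)$ has degree one about $0$ and $\phi$ preserves augmentations, so $F([Q])$ is the constant $0$-cochain $\pm 1$.

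Suppose that $|F(\tau)|<\varepsilon p^k$ for all $\tau$. We construct $J:C_j(Q)\to C^{q-j-1}(X_k)$ by induction on $j$, so that
\[
 \delta J+J\partial=F,\qquad |J(\tau)|\leq C\varepsilon p^k,\qquad J=0\textup{ on }\partial Q\textup{ and in degree }q.
\]
Given $J$ on the faces of $\tau$, the cochain $F(\tau)-J(\partial\tau)$ is a cocycle whose support has size at most $C\varepsilon p^k$. If $\varepsilon$ is small enough, Proposition \ref{prop:fill} provides $J(\tau)$ when $\dim\tau<q$, and shows that this cocycle vanishes when $\dim\tau=q$. There are only $q+1$ stages, so the constants stay bounded. Now $F([Q])=J(\partial[Q])=0$, a contradiction.
\end{proof}

\section{A submanifold of codimension two}\label{sec:N}

This section is devoted to the following result. Neither $N$ nor its covers are required to be connected.

\begin{theorem}\label{thm:N}
There is a closed smooth $d$-dimensional submanifold $N\subset\R^{d+2}$ with trivial normal bundle, and a principal $\Gamma$-bundle $\widetilde N\to N$, with the following properties.
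\begin{enumerate}
\item[(i)] There is a $\Gamma$-equivariant, augmentation-preserving chain map from $C_{\leq d-1}(\cB)$ to the singular chains of $\widetilde N$.
\item[(ii)] For each $k\geq 1$ there is a smooth map $u_k:\widetilde N\to S^1\subset\C$ with
\[
 u_k(\gamma x)=e^{2\pi i\chi_k(\gamma)/p}\,u_k(x)\qquad\textup{for all }\gamma\in\Gamma_{k-1}.
\]
The derivatives of $u_k$ of each order are bounded independently of $k$, with respect to the metric lifted from $N$.
\end{enumerate}
\end{theorem}

We express each condition in terms of group homology, and then realise a single homology class by a submanifold.

\subsection{Chain maps as homology classes}

Let $P=C_{\leq d-1}(\cB)$, a complex of finitely generated free $\Q\Gamma$-modules. Its dual $P^j=\Hom_\Gamma(P_j,\Q\Gamma)$ consists of the compactly supported cochains on $\cB$. As $H^j_c(\cB;\Q)=0$ for $j<d$, there is an exact sequence
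\[
 0\to P^0\to P^1\to\cdots\to P^{d-1}\to\cD\to 0,
\]
where $\cD$ is defined to be the cokernel. We pass between left and right modules using $\gamma\mapsto\gamma^{-1}$.

\begin{lemma}\label{lem:kappa}
There is a class $\kappa\in H_{d-1}(\Gamma;\cD)$ with the following property. If $\widetilde N\to N$ is a principal $\Gamma$-bundle over a manifold, and $\kappa$ lies in the image of $H_{d-1}(N;\cD)\to H_{d-1}(\Gamma;\cD)$, then Theorem \ref{thm:N}(i) holds.
\end{lemma}

\begin{proof}
Let $A$ be a non-negatively graded complex of free $\Q\Gamma$-modules. We have $\Hom_\Gamma(P_j,A_i)=P^j\otimes_\Gamma A_i$, and tensoring with each $A_i$ preserves the exact sequence above. Hence there is an isomorphism, natural in $A$, between the group of homotopy classes of equivariant chain maps $P\to A$ and $H_{d-1}(\cD\otimes_\Gamma A)$.

Take $A$ to be the singular chains of $\cB$, which is a model for $E\Gamma$, and let $\kappa$ correspond to the inclusion of $P$. A preimage of $\kappa$ in $H_{d-1}(N;\cD)$ gives an equivariant chain map $P\to C_*(\widetilde N)$. Its composite with the map induced by a classifying map $\widetilde N\to\cB$ is homotopic to the inclusion. It therefore preserves augmentations.
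\end{proof}

\subsection{Lifting all the characters at once}

Let $\Omega=\bigsqcup_{k\geq 1}\Gamma/\Gamma_{k-1}$, and let $L$ be the group of bounded functions $\Omega\to\Z$, with the action $(\gamma a)(\omega)=a(\gamma^{-1}\omega)$. Choose a representative $t_\omega$ of each coset $\omega$, with $t_\omega=1$ when $\omega$ is the trivial coset $\omega_k=\Gamma_{k-1}$. The formula
\[
 w(\gamma)(\omega)=\chi_k\big(t_\omega^{-1}\,\gamma\,t_{\gamma^{-1}\omega}\big)\qquad(\omega\in\Gamma/\Gamma_{k-1})
\]
defines a map $w:\Gamma\to(\Z/p)^\Omega=L/pL$ satisfying $w(\gamma\gamma')=w(\gamma)+\gamma w(\gamma')$. Therefore
\[
 \Lambda=\{(a,\gamma)\in L\rtimes\Gamma\ :\ a\equiv w(\gamma)\bmod pL\}
\]
is a subgroup of $L\rtimes\Gamma$. It is an extension of $\Gamma$ by $pL$.

\begin{lemma}\label{lem:u}
Let $N$ be a closed manifold. If a principal $\Gamma$-bundle $\widetilde N\to N$ is induced from a principal $\Lambda$-bundle $\widehat N\to N$, then Theorem \ref{thm:N}(ii) holds.
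\end{lemma}

\begin{proof}
The group $\Lambda$ acts on the Banach space $\ell^\infty(\Omega,\R)$ by the affine isometries $(a,\gamma)\cdot v=a+\gamma v$. Choose a compactly supported smooth function $\psi$ on $\widehat N$ whose $\Lambda$-translates sum to $1$, and set
\[
 \Theta(x)=\sum_{h\in\Lambda}\psi(h^{-1}x)\,(h\cdot 0).
\]
This sum is locally finite, and $\Theta$ is equivariant. Its derivatives of each positive order are bounded in the supremum norm on compact sets, and hence everywhere.

Put $u_k(x)=\exp\big(2\pi i\,\Theta(x)(\omega_k)/p\big)$. This is invariant under $pL$, so it descends to $\widetilde N$, and its derivatives are bounded independently of $k$. If $\gamma\in\Gamma_{k-1}$, then $\gamma$ fixes $\omega_k$ and $w(\gamma)(\omega_k)=\chi_k(\gamma)$. This gives the required transformation rule.
\end{proof}

Recall that a torsion-free abelian group $A$ has $H_j(A;\Q)=\bigwedge^j(A\otimes\Q)$.

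\begin{lemma}\label{lem:onto1}
The map $H_*(\Lambda;\cD)\to H_*(\Gamma;\cD)$ is surjective.
\end{lemma}

\begin{proof}
The group $L$ acts trivially on the rational vector space $\cD$, and $pL\otimes\Q=L\otimes\Q$. So $H_*(pL;\cD)\to H_*(L;\cD)$ is an isomorphism. Comparing Hochschild-Serre spectral sequences, we see that $H_*(\Lambda;\cD)\to H_*(L\rtimes\Gamma;\cD)$ is an isomorphism. Finally, the projection $L\rtimes\Gamma\to\Gamma$ has a section.
\end{proof}

\subsection{Removing the twisted coefficients}

Let $G=\cD\rtimes\Lambda$, with projection $\pi:G\to\Lambda$. Let $\xi\in H^1(G;\cD)$ be the class of the cocycle $(a,h)\mapsto a$. The weight argument below is usually known as Lieberman's trick.

\begin{lemma}\label{lem:onto2}
The map $H_d(G;\Q)\to H_{d-1}(\Lambda;\cD)$ given by $z\mapsto\pi_*(\xi\cap z)$ is surjective.
\end{lemma}

\begin{proof}
Write $\cD^*=\Hom(\cD,\Q)$. It suffices to prove that the dual map is injective. Up to sign, this is the map
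\[
 H^{d-1}(\Lambda;\cD^*)\to H^d(G;\Q),\qquad \alpha\mapsto\pi^*\alpha\cup\xi,
\]
where the coefficients are paired by evaluation.

Consider the Hochschild-Serre spectral sequence
\[
 E_2^{i,j}=H^i(\Lambda;H^j(\cD;\Q))\Longrightarrow H^{i+j}(G;\Q).
\]
The automorphism $(a,h)\mapsto(2a,h)$ of $G$ acts on row $j$ as multiplication by $2^j$. It commutes with the differentials, so they all vanish.

The class $\xi$ restricts to the identity in $H^1(\cD;\cD)=\Hom(\cD,\cD)$. By multiplicativity, $\pi^*\alpha\cup\xi$ has filtration at least $d-1$, and its image in
\[
 E_\infty^{d-1,1}=E_2^{d-1,1}=H^{d-1}(\Lambda;\cD^*)
\]
is $\pm\alpha$. Hence it is non-zero whenever $\alpha$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:N}]
By Lemmas \ref{lem:onto1} and \ref{lem:onto2}, there is some $z\in H_d(G;\Q)$ such that $\xi\cap z$ maps to $\kappa\in H_{d-1}(\Gamma;\cD)$. Choose a finite subcomplex $K\subseteq BG$ which carries $z$.

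The Thom space of the trivial bundle $K\times\R^2$ is $\Sigma^2(K_+)$. It is a simply connected suspension, so it has the rational homotopy type of a wedge of spheres \cite[Theorem 24.5]{FHT}. In particular, its rational Hurewicz map is surjective. Thus, for some integer $m\neq 0$, the class corresponding to $mz$ under the Thom isomorphism is represented by a map $S^{d+2}\to\Sigma^2(K_+)$.

Following Pontryagin and Thom, we make this map transverse to the zero section and let $N$ be the preimage of that section. Then $N$ is a closed $d$-dimensional submanifold of $\R^{d+2}\subset S^{d+2}$ with framed normal bundle, and it comes with a map $\nu:N\to BG$ satisfying $\nu_*[N]=mz$.

The homomorphisms $G\to\Lambda\to\Gamma$ give principal bundles $\widehat N$ and $\widetilde N$, so (ii) holds by Lemma \ref{lem:u}. By naturality of the cap product, the class $\frac1m\,\nu^*\xi\cap[N]\in H_{d-1}(N;\cD)$ maps to $\kappa$. So (i) holds by Lemma \ref{lem:kappa}.
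\end{proof}

\section{The metrics}\label{sec:metric}

Let $N$ be given by Theorem \ref{thm:N}. Identify a closed tubular neighbourhood $V\subset\R^n$ of $N$ with $N\times\{z\in\C:|z|\leq 1\}$. Put
\[
 N_k=\Gamma_k\backslash\widetilde N\qquad\textup{and}\qquad V_k=N_k\times\{|z|\leq 1\}.
\]
Then $V_k$ is a $p^k$-fold cover of $V$, and we equip it with the flat metric $h_k$ lifted from $\R^n$. We write $V_k(t)$ for the closed subset of $V_k$ on which $|z|\leq t$.

\begin{proposition}\label{prop:metric}
Let $M$ be a closed smooth $n$-manifold. There are metrics $g_k$ on $M$ such that
\begin{enumerate}
\item[(i)] their sectional curvatures are uniformly bounded, and their injectivity radii are uniformly bounded below;
\item[(ii)] $cp^k\leq\vol(M,g_k)\leq Cp^k$;
\item[(iii)] there is a smooth embedding $E_k:V_k\to M$ with $E_k^*g_k=h_k$ on $V_k(\frac23)$.
\end{enumerate}
\end{proposition}

\begin{proof}
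\textbf{Step 1: nesting the tubes.} The map $u_k$ descends to $N_k$. Let $\pi_k:N_k\to N_{k-1}$ be the covering map, and define
\[
 e_k:V_k\to V_{k-1},\qquad e_k(x,z)=\Big(\pi_k(x),\ \frac{u_k(x)}{4}+\frac{z}{10p}\Big).
\]
Its image lies in $V_{k-1}(\frac13)$.

If $x\neq x'$ have the same image under $\pi_k$, then $u_k(x')/u_k(x)$ is a non-trivial $p$th root of unity. Hence $\frac14|u_k(x)-u_k(x')|\geq\frac12\sin(\pi/p)\geq 1/p$, and so $e_k$ is injective. It is a local diffeomorphism, with local inverses
\[
 (x,z)\mapsto\big(x,\,10p\,(z-u_k(x)/4)\big).
\]
By Theorem \ref{thm:N}(ii), the derivatives of $e_k$ and $e_k^{-1}$ of each order are bounded independently of $k$.

Use a chart of $M$ to choose an embedding $E_0:V_0\to M$, and set $E_k=E_{k-1}\circ e_k$.

\textbf{Step 2: defining the metrics.} Fix a smooth function $\psi:\C\to[0,1]$ which equals $1$ for $|z|\leq\frac23$ and $0$ for $|z|\geq\frac56$. Let $g_{-1}$ be any metric on $M$. Define $g_k$ to equal $g_{k-1}$ outside $E_k(V_k)$, and on $E_k(V_k)$ by
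\[
 E_k^*g_k=\psi(z)\,h_k+(1-\psi(z))\,E_k^*g_{k-1}.
\]
This gives (iii). Note also that $E_k^*g_{k-1}=e_k^*h_{k-1}$ for $k\geq 1$.

\textbf{Step 3: uniform bounds.} Fix $k$. Outside $E_0(V_0(\frac12))$, the metric $g_k$ is the fixed metric $g_0$. Consider a point $x\in E_0(V_0(\frac35))$, and let $j\leq k$ be maximal with $x\in E_j(V_j(\frac35))$. We regard $x$ as a point of $V_j$.

There is some $r>0$, independent of $x,j,k$, such that the $h_j$-ball $B$ of radius $r$ about $x$ is Euclidean and lies in $V_j(\frac23)$. If $j=k$, then $g_k=h_j$ on $B$.

Suppose $j<k$. A path from $x$ to $e_{j+1}(V_{j+1}(\frac12))$ must cross the image of the shell $\frac12\leq|z|\leq\frac35$, so it has length at least $c$. After decreasing $r$ uniformly, we may assume that $B$ misses this set. Then $g_k=g_{j+1}$ on $B$. This metric equals $h_j$ outside the image of $e_{j+1}$, and on that image it equals
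\[
 (1-\psi\circ e_{j+1}^{-1})\,h_j+(\psi\circ e_{j+1}^{-1})\,(e_{j+1})_*h_{j+1}.
\]
By Step 1, it is uniformly biLipschitz to $h_j$, with uniformly bounded derivatives.

So every point of $M$ is the centre of a coordinate ball of uniform radius on which $g_k$ satisfies uniform smooth bounds. This proves (i). The points with a given value of $j$ have total volume at most $C\vol(V_j,h_j)\leq Cp^j$. Summing over $j\leq k$ gives the upper bound in (ii), and the lower bound follows from (iii).
\end{proof}

Rescaling all the $g_k$ by one constant gives metrics of bounded geometry. By (i), this changes volumes and contents by bounded factors. We may therefore work with the unscaled metrics.

\section{Lower bounds}\label{sec:lower}

From now on we identify $V_k$ with its image in $M$. Let $U\subset\R^n$ be the interior of $V_0(\frac12)$, and let $\widetilde U$ and $U_k=\Gamma_k\backslash\widetilde U\subset V_k$ be the corresponding covers. Fix a locally finite triangulation of $U$ by Euclidean simplices.

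The singular chains of $\widetilde N$ are equivariantly chain homotopy equivalent to the simplicial chains of $\widetilde U$. So Theorem \ref{thm:N}(i) gives an equivariant, augmentation-preserving chain map $C_{\leq d-1}(\cB)\to C_*(\widetilde U)$ with values in simplicial chains. It descends to augmentation-preserving chain maps
\[
 \phi_k:C_{\leq d-1}(X_k)\to C_*(U_k).
\]
Let $S_k\subset U_k$ be the union of the sets $\langle\phi_k(\sigma)\rangle$.

There are only finitely many $\Gamma$-orbits of simplices in $\cB$, and $\Gamma$ acts properly on $\widetilde U$. Hence there is some $\rho>0$ such that the following hold for all $k$.
\begin{enumerate}
\item[(a)] Each $\phi_k(\sigma)$ involves at most $C$ Euclidean simplices, each of diameter at most $C$.
\item[(b)] For $x\in S_k$ and $v\in\R^n$ with $|v|\leq\rho$, lifting a straight segment defines a point $x+v\in U_k$.
\item[(c)] Every $g_k$-ball of radius at most $\rho$ which meets $U_k$ projects isometrically to a Euclidean ball in $\R^n$. It meets the closed $\rho$-neighbourhood of $\langle\phi_k(\sigma)\rangle$ for at most $C$ simplices $\sigma$.
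\end{enumerate}

\subsection{Waists}

A fibre of small content can still meet many simplices. We avoid this by translating the chains by random vectors, which vary with the fibre.

\begin{lemma}\label{lem:random}
Let $0\leq j\leq q\leq d-1$, and let $A\subseteq M$ satisfy $\HC^{n-q}_{g_k}(A)<W$. Choose $v_0,\ldots,v_j$ independently and uniformly in the ball of radius $\rho$ in $\R^n$, and let $D$ be their convex hull. The expected number of $(q-j)$-simplices $\sigma$ of $X_k$ for which $\langle\phi_k(\sigma)\rangle+D$ meets $A$ is at most $CW$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:metric}(i), we can cover $A$ by balls of radii $r_i\leq\rho$ with $\sum r_i^{n-q}\leq CW$. Using (a) and (c), it suffices to prove the following. If $\Sigma\subset\R^n$ is a $(q-j)$-simplex of bounded diameter and $B\subset\R^n$ is a ball of radius $r\leq\rho$, then $\Sigma+D$ meets $B$ with probability at most $Cr^{n-q}$.

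Change variables to $v_0$ and the differences $v_i-v_0$. These have bounded joint density and bounded range. Fix the differences. The values of $v_0$ for which $\Sigma+D$ meets $B$ lie in the $r$-neighbourhood of a convex set of dimension at most $q$ and bounded diameter. This neighbourhood has volume at most $Cr^{n-q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $1\leq q\leq n-3=d-1$, and let $f:M\to\R^q$ be continuous. Suppose that $\HC^{n-q}_{g_k}(f^{-1}(y))<W$ for every $y$. By Proposition \ref{prop:metric}(ii), it is enough to prove that $W\geq cp^k$.

Choose a cube $Q$ centred at $0$ which contains $f(M)$ in its interior. As $M$ is compact, any open cover of a fibre also covers all nearby fibres. So for every sufficiently fine triangulation of $Q$, each closed simplex $\tau$ satisfies $\HC^{n-q}_{g_k}(f^{-1}(\tau))<W$. We take the standard triangulation of a fine cubical grid. Each of its simplices meets at most $\Delta=\Delta(q)$ others.

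For each vertex $w$ of $Q$, choose $v(w)$ independently and uniformly in the ball of radius $\rho$ in $\R^n$. Extend $v$ affinely over the simplices of $Q$. Let $Y_\tau$ be the number of simplices $\sigma$ of $X_k$ of dimension $q-\dim\tau$ such that
\[
 \big(\langle\phi_k(\sigma)\rangle+v(\tau)\big)\cap f^{-1}(\tau)\neq\emptyset .
\]
By Lemma \ref{lem:random}, $\E[Y_\tau]\leq CW$. So the event $Y_\tau>4\Delta CW$ has probability at most $1/(4\Delta)$. It depends only on the vectors at the vertices of $\tau$. By the Lov\'asz local lemma \cite{EL}, there is a choice of $v$ for which $Y_\tau\leq 4\Delta CW$ for every $\tau$.

Now apply Proposition \ref{prop:overlap} to $\phi_k$ and the map
\[
 S_k\times Q\to\R^q,\qquad (x,y)\mapsto f(x+v(y)).
\]
If $f(x+v(y))=y$ for some $(x,y)\in\langle\phi_k(\sigma)\rangle\times\tau$, then $\sigma$ is counted by $Y_\tau$. Hence $\varepsilon p^k\leq Y_\tau\leq 4\Delta CW$ for some $\tau$, as required.
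\end{proof}

\subsection{Topological expanders}

\begin{proof}[Proof of Corollary \ref{cor:tri}]
Let $K_k$ be bounded degree triangulations of $M$ which are uniformly biLipschitz to $(M,g_k)$. For each $q\leq n$, the number of $q$-simplices of $K_k$ is comparable to $p^k$.

The cover of $M$ by the open stars of $K_k$ has Lebesgue number bounded below. So after a bounded number of barycentric subdivisions, the inclusion $S_k\to M$ has a simplicial approximation, which moves points a bounded distance. Composing it with $\phi_k$ gives an augmentation-preserving chain map $\phi_k':C_{\leq d-1}(X_k)\to C_*(K_k)$. By (c) and Proposition \ref{prop:metric}(i), each simplex of $K_k$ meets $\langle\phi'_k(\sigma)\rangle$ for at most $C$ simplices $\sigma$.

Let $q\leq d-1$, and let $f$ be a continuous map from the $q$-skeleton of $K_k$ to $\R^q$. Suppose that every fibre of $f$ meets at most $W$ closed $q$-simplices. The images of these simplices are compact. So if $Q$ is a large, sufficiently finely triangulated cube, then $f^{-1}(\tau)$ meets at most $W$ closed $q$-simplices for each simplex $\tau$ of $Q$.

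The map $\phi'_k$ sends chains of degree at most $q$ into the $q$-skeleton, and each point of that skeleton lies in a closed $q$-simplex. Therefore each $f^{-1}(\tau)$ meets $\langle\phi'_k(\sigma)\rangle$ for at most $CW$ simplices $\sigma$ of dimension at most $q$. Proposition \ref{prop:overlap}, applied to $\phi'_k$ and $(x,y)\mapsto f(x)$, now gives $CW\geq\varepsilon p^k$.
\end{proof}

\end{document}
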